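\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsp}{\operatorname{LSP}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\HH}{\mathcal{H}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{Isospectral Convex Domains with Different Length Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Laplace spectrum of a bounded convex Euclidean domain does not determine the set of lengths of its periodic billiard orbits. In every dimension $n\ge 18$, we construct two convex domains with the same Dirichlet and the same Neumann eigenvalues, each of which has a periodic orbit whose length lies outside the closure of the length spectrum of the other. The domains are cut out of a single real analytic, strictly convex body by two Weyl chambers. They therefore have corners, across which the billiard flow extends continuously. Isospectrality comes from a linear relation between the Molien series of three reflection groups. A second relation gives the same conclusion when orbits that run along the boundary are not counted.
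\end{abstract}

\maketitle

\section{Main results}

A string of length $\ell$ with fixed ends has frequencies $\pi k/\ell$, and a ball bouncing between its ends has periodic orbits of lengths $2k\ell$, where $k=1,2,\dots$. Either list determines the other. Both lists make sense for a bounded convex domain $\Omega\subset\R^n$. The first comes from the eigenvalue problem
\[
-\Delta \varphi_j=\lambda_j^2\varphi_j
\]
with Dirichlet or Neumann boundary conditions. The second is the \textbf{length spectrum} $\lsp(\Omega)$, the set of lengths of periodic billiard orbits, including iterates and orbits which glide along the boundary. When $\Omega$ is smooth and strictly convex, the two are linked by the Poisson relation of Andersson and Melrose \cite{AM77}:
\begin{equation}\label{poisson}
\operatorname{SingSupp}\sum_j\cos(t\lambda_j)\subset\{0\}\cup\pm\overline{\lsp(\Omega)}.
\end{equation}
Generically this is an equality \cite{PS17}, and the lengths can then be read off from the eigenvalues. In general, orbits of equal length contribute with different phases and may cancel. This leaves open the question of whether isospectral domains must have the same length spectrum. Our main result is that they need not.

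\begin{theo}\label{main}
For every $n\ge18$, there exist bounded convex domains $\Omega_+,\Omega_-\subset\R^n$ with the same Dirichlet spectrum and the same Neumann spectrum, counted with multiplicity, together with numbers $L_+$ and $L_-$ such that
\[
L_+\in\lsp(\Omega_+)\setminus\overline{\lsp(\Omega_-)},\qquad
L_-\in\lsp(\Omega_-)\setminus\overline{\lsp(\Omega_+)}.
\]
The domains are the intersections of one strictly convex body, whose boundary is real analytic, with two Weyl chambers.
\end{theo}

In particular, the two sides of \eqref{poisson} differ for at least one of these domains. All dihedral angles of $\Omega_\pm$ have the form $\pi/m$, so there is no ambiguity in continuing an orbit through a corner (Definition \ref{deforbit}).

The orbits of length $L_\pm$ which we construct lie in a flat face of the boundary, as the bouncing ball orbit along the diameter of a half disc does. One may prefer to count only \textbf{interior} orbits, meaning those which touch the boundary at a discrete set of times. Denote the set of their lengths by $\lsp^\circ(\Omega)$. This set is not a spectral invariant either.

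\begin{theo}\label{interior}
Theorem \ref{main} also holds, for a different pair of domains, with $\lsp^\circ$ in place of $\lsp$.
\end{theo}

\begin{cor}\label{many}
For all $r\ge1$ and $n\ge36r$, there exist $2^r$ bounded convex domains in $\R^n$ with the same Dirichlet and the same Neumann spectrum, any two of which differ in both $\lsp$ and $\lsp^\circ$.
\end{cor}

The flat faces and the high dimension are both used in the construction. We do not settle the question for domains with smooth boundary, or for planar domains.

\subsection{A relation between Molien series}
The \textbf{Molien series} $M_X(z)$ of a finite group $X\subset\Or(6)$ is the generating function for the dimensions of its spaces of invariant polynomials. For a reflection group, its poles are exactly the eigenvalues of the elements of $X$ \cite{Sp74}. Theorem \ref{main} rests on the groups
\[
X_1=I_2(5)\times G_2\times A_1\times A_1,\qquad X_2=B_3\times A_2\times A_1,\qquad X_3=A_4\times A_2,
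\]
whose Molien series satisfy $M_{X_1}+M_{X_3}=2M_{X_2}$. Consequently,
\begin{equation}\label{detintro}
\det\big(M_{X_j}(z_i)\big)_{1\le i,j\le3}\equiv0.
\end{equation}
The three even terms of this determinant govern the spectrum of $\Omega_+$, and the three odd terms govern that of $\Omega_-$.

Each group has eigenvalues of exactly two of the orders $4$, $5$ and $6$. Let $z_1,z_2,z_3$ approach roots of unity of orders $6$, $4$ and $5$. Only two terms of \eqref{detintro} are then singular in all three variables, and both are even, so their leading singularities cancel each other. These terms correspond to two families of periodic orbits of equal length in $\Omega_+$, which have no counterpart in $\Omega_-$.

\subsection{Outline of the proof}\mbox{}

\smallskip\noindent\textbf{Step 1.} Write $\R^n=\R^6\oplus\R^6\oplus\R^6\oplus\R^{n-18}$. Take a convex body $K$ which is invariant under $\Or(6)^3$ and under cyclic permutations of the three copies of $\R^6$. Let $\Omega_+$ and $\Omega_-$ be its intersections with chambers of $X_1\times X_2\times X_3$ and $X_1\times X_3\times X_2$. These are isospectral for every such $K$.

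\smallskip\noindent\textbf{Step 2.} If $K$ is $C^1$-close to the unit ball, angular momentum is almost conserved. We deduce that an orbit of length at most $1.03$ hits $\partial K$ exactly once per period. Its length is then found by solving one of finitely many explicit systems of equations, indexed by a triple of rotation angles which we call its \emph{type}.

\smallskip\noindent\textbf{Step 3.} We write down a body $K$ for which $\Omega_+$ has a short orbit with rotation angles $2\pi/6$, $2\pi/4$ and $2\pi/5$. No cyclic permutation of this type is available in $\Omega_-$.

\smallskip\noindent\textbf{Step 4.} We deform $K$, keeping only the cyclic symmetry among the permutations of the three copies of $\R^6$. The chosen orbit becomes shorter to first order, while no orbit of the same length in $\Omega_-$ does.

\subsection{Structure of the paper}
Section \ref{background} discusses earlier work. Section \ref{prelim} describes the billiard flow and the spectrum of a domain cut out by a Weyl chamber. In Section \ref{triples}, we introduce the reflection groups and prove isospectrality. Short orbits are classified in Section \ref{short}, and the deformation of $K$ is analyzed in Section \ref{deform}. Section \ref{proofs} completes the proofs.

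\section{Background}\label{background}

\subsection{Trace formulae}
The link between eigenvalues and lengths on a general closed manifold was established by Colin de Verdi\`ere \cite{CdV73}, Chazarain \cite{Ch74}, and Duistermaat and Guillemin \cite{DG75}. It was extended to manifolds with boundary in \cite{AM77} and \cite{GM79}. The possibility that a multiple length is absent from the singular support is discussed in Zelditch's survey \cite{Ze14}, and it is the reason why many inverse spectral theorems assume that certain lengths are simple.

Gordon \cite{Go86} showed that the \emph{multiplicities} of lengths are not spectral invariants of closed manifolds. On the other hand, Miatello and Rossetti \cite{MR03} proved that the spectrum of a closed flat manifold does determine its \emph{set} of lengths. Theorem \ref{main} shows that the analogous statement fails for flat domains. For the converse question, Fulling and Kuchment \cite{FK05} showed that planar domains with the same length spectrum need not be isospectral.

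\subsection{Isospectral domains}
The first Euclidean counterexamples to Kac's question \cite{Ka66} are due to Urakawa \cite{Ur82}, building on work of B\'erard and Besson \cite{BB80}. They are intersections of a ball with the chambers of two reflection groups having the same degrees. Gordon, Webb and Wolpert \cite{GWW92} found planar examples, and Gordon and Webb \cite{GW94} gave further convex ones in higher dimensions.

The constructions of \cite{Ur82} and \cite{GWW92} preserve lengths. For transplantable planar domains, this was shown by Okada and Shudo \cite{OS01}. In Urakawa's examples, the lengths depend only on the maximal dimensions of eigenspaces of group elements, which the degrees determine by a theorem of Springer \cite{Sp74}. To our knowledge, no isospectral Euclidean domains with different length spectra were previously known in any dimension.

We keep Urakawa's chambers but replace the ball by a less symmetric body. The device of combining a vanishing determinant with invariance under even permutations is due to Larsen and Pink \cite{LP90}. They used it to construct subgroups with the same dimension data, which Sutton \cite{Su02} turned into isospectral homogeneous spaces.

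\subsection{Recent progress}
The closest earlier result in the direction of Theorem \ref{main} is that of Koval and Vig \cite{KV24}. For each finite $N$, they make orbits of equal length cancel in a smooth, strictly convex planar domain, so that the wave trace is $C^N$ near that length. Their construction does not produce isospectral pairs. In the positive direction, Zhou \cite{Zh26} proved that the Dirichlet spectrum of a smooth, strictly convex planar domain determines its Marvizi--Melrose invariants, which describe the lengths of orbits close to the boundary.

\section{Notation and preliminaries}\label{prelim}

Let $W\subset\Or(n)$ be a finite reflection group, which may act trivially on a subspace. Its reflecting hyperplanes are called \textbf{mirrors}. Let $C$ be an open chamber. Each $W$-orbit meets $\overline C$ exactly once \cite[\S1.12]{Hu90}, and this defines a Lipschitz \textbf{folding map} $f:\R^n\to\overline C$.

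By an \textbf{oval} we mean a bounded open convex set $K\subset\R^n$ whose boundary is smooth and has positive definite second fundamental form. Its outward unit normal is denoted by $\nu$. If $K$ is $W$-invariant, we call the convex domain $\Omega=K\cap C$ the \textbf{$W$-sector} of $K$.

\subsection{Billiards in a sector}
A billiard orbit in $K$ is a unit speed curve $\gamma:\R\to\overline K$ of one of two kinds. Either it is a geodesic of $\partial K$, or it is a polygonal path whose vertices lie on $\partial K$, occur at a locally finite set of times, and obey the law of reflection. Two orbits which agree on an interval agree everywhere.

\begin{defi}\label{deforbit}
A \textbf{billiard orbit} in the sector $\Omega$ is a curve $f\circ\gamma$, where $\gamma$ is a billiard orbit in $K$. The set of all positive periods of such curves is $\lsp(\Omega)$. The set of positive periods of those which lie in $\partial\Omega$ only at a discrete set of times is $\lsp^\circ(\Omega)$.
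\end{defi}

By unfolding, every ordinary billiard orbit in $\Omega$ which avoids the corners has this form. Definition \ref{deforbit} is the usual continuous extension of the flow to the remaining initial conditions; see \cite{La22}.

\begin{lemm}\label{twisted}
The orbit $f\circ\gamma$ has period $L$ if and only if there is a $w\in W$ such that
\begin{equation}\label{tw}
\gamma(t+L)=w\gamma(t)\qquad\text{for all }t\in\R.
\end{equation}
\end{lemm}

\begin{proof}
If $f\circ\gamma$ has period $L$, the finitely many closed sets $\{t:\gamma(t+L)=w\gamma(t)\}$ cover $\R$, so one of them contains an interval. Both sides of \eqref{tw} are orbits in $K$, so for this $w$ they agree everywhere. The converse is clear.
\end{proof}

\begin{rema}
Orbits through corners have to be counted, since otherwise even Urakawa's pairs would have different lengths. Let $K$ be the unit ball in $\R^5$. The groups $A_3\times G_2$ and $B_3\times A_2$ have the same degrees, so their sectors are isospectral.

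In the first group, let $w$ consist of a $3$-cycle and a rotation by $2\pi/3$. The six mirrors of $A_3$ meet the rotation plane of the $3$-cycle in distinct lines. Hence all twelve mirrors meet a generic rotation plane of $w$ in distinct lines, and a generic inscribed equilateral triangle in that plane folds to an orbit of length $\sqrt3$ which avoids the corners.

For the second group, an orbit satisfying \eqref{tw} with $L=\sqrt3$ lies in a plane which $w$ rotates through an angle in $[L,\pi L/2]$. This angle must be $2\pi/3$. After changing signs of coordinates, the $B_3$-component $(a,b,c)$ of the orbit satisfies $a+b+c=0$, so the orbit meets the mirrors $a=0$ and $b+c=0$ simultaneously. Thus both sectors have orbits of length $\sqrt3$, but in the second they all hit a corner.
\end{rema}

\subsection{The spectrum of a sector}
A function $\varphi$ is \textbf{anti-invariant} if $\varphi\circ w=\det(w)\varphi$ for all $w\in W$. The following reflection principle is standard (cf.\ \cite{BB80}, \cite{Ur82}).

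\begin{lemm}\label{reflect}
The multiplicity of a Neumann eigenvalue of $\Omega$ is the dimension of the space of $W$-invariant functions in the corresponding Neumann eigenspace of $K$. The same holds for Dirichlet eigenvalues and anti-invariant functions.
\end{lemm}

\begin{proof}
On invariant or anti-invariant functions, restriction to $\Omega$ divides both $\int|\varphi|^2$ and $\int|\nabla\varphi|^2$ by $|W|$. It therefore suffices to match the form domains. Lipschitz functions are dense in $H^1(\Omega)$ and extend to invariant Lipschitz functions on $K$ by composition with $f$. Hence the invariant part of $H^1(K)$ restricts onto $H^1(\Omega)$.

By averaging, the anti-invariant elements of $C_c^\infty(K)$ are dense in the anti-invariant part of $H^1_0(K)$. They vanish on all mirrors, so they restrict to elements of $H^1_0(\Omega)$. Conversely, every element of $C_c^\infty(\Omega)$ extends to an anti-invariant element of $C_c^\infty(K)$.
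\end{proof}

Let $X\subset\Or(6)$ be a finite reflection group. By Chevalley's theorem, its invariant polynomials form a polynomial algebra with homogeneous generators of degrees $d_1,\dots,d_6$, where each trivial summand of $\R^6$ contributes a degree $1$. The anti-invariant polynomials form a free module of rank one over this algebra, with a generator of degree $N_X=\sum(d_i-1)$. See \cite[\S\S3.5, 3.9, 3.13]{Hu90}. In particular,
\[
M_X(z)=\prod_{i=1}^6\frac1{1-z^{d_i}}.
\]
Let $\HH_k$ be the space of homogeneous harmonic polynomials of degree $k$ on $\R^6$. It is an invariant complement to the multiples of $|x|^2$ among the homogeneous polynomials of degree $k$. The dimensions of its invariant and anti-invariant subspaces therefore have the generating functions
\begin{equation}\label{harm}
(1-z^2)M_X(z)\qquad\text{and}\qquad z^{N_X}(1-z^2)M_X(z).
\end{equation}

\section{Dependent triples of reflection groups}\label{triples}

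From now on $n\ge18$, and points of $\R^n$ are written as $x=(x_1,x_2,x_3,y)$ with $x_i\in\R^6$ and $y\in\R^{n-18}$. The group $\Or(6)^3$ acts on the $x_i$ and fixes $y$.

\begin{defi}
Three finite reflection groups $X_1,X_2,X_3\subset\Or(6)$ form a \textbf{dependent triple} if $N_{X_1}=N_{X_2}=N_{X_3}$ and their Molien series are linearly dependent. We then set
\[
W_+=X_1\times X_2\times X_3,\qquad W_-=X_1\times X_3\times X_2.
\]
\end{defi}

\subsection{Isospectrality}

\begin{prop}\label{iso}
Let $K$ be an oval which is invariant under $\Or(6)^3$ and under the shift $(x_1,x_2,x_3,y)\mapsto(x_2,x_3,x_1,y)$. For any dependent triple, the $W_+$-sector and the $W_-$-sector of $K$ have the same Dirichlet spectrum and the same Neumann spectrum.
\end{prop}

\begin{proof}
Let $E$ be a Neumann eigenspace of $K$. Expanding in spherical harmonics in each $x_i$, we obtain a decomposition
\[
E\cong\bigoplus_{k=(k_1,k_2,k_3)}m(k)\,\HH_{k_1}\otimes\HH_{k_2}\otimes\HH_{k_3}
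\]
into pairwise inequivalent irreducible representations of $\Or(6)^3$, with finitely many nonzero multiplicities $m(k)$. The shift preserves $E$ and permutes the factors of $\Or(6)^3$ cyclically. Hence $m(k)$ is invariant under cyclic permutations of $k$.

Let $a_j(l)$ be the dimension of the space of $X_j$-invariants in $\HH_l$. By Lemma \ref{reflect}, the multiplicities of our eigenvalue in the two sectors differ by
\[
\sum_km(k)\big(a_1(k_1)a_2(k_2)a_3(k_3)-a_1(k_1)a_3(k_2)a_2(k_3)\big).
\]
Averaging over the cyclic permutations of $k$ turns this sum into
\[
\frac13\sum_km(k)\det\big(a_j(k_i)\big)_{1\le i,j\le3}.
\]
The sequences $a_1,a_2,a_3$ are linearly dependent by \eqref{harm}, so every determinant vanishes. For the Dirichlet problem, we replace invariants by anti-invariants. The three sequences are again linearly dependent, because the numbers $N_{X_j}$ are equal.
\end{proof}

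\subsection{Two examples}
We use the following groups, each acting on $\R^6$ by its reflection representation plus a trivial summand when its rank is less than $6$. Here $I_2(m)$ is the dihedral group of order $2m$, and $G_2=I_2(6)$.
\[
\begin{array}{c|l|l|l}
\text{Triple}&\text{Group}&\text{Degrees}&\text{Orders of eigenvalues}\\ \hline
&X_1=I_2(5)\times G_2\times A_1\times A_1&2,2,2,2,5,6&1,2,3,5,6\\
\mathrm{I}&X_2=B_3\times A_2\times A_1&2,2,2,3,4,6&1,2,3,4,6\\
&X_3=A_4\times A_2&2,2,3,3,4,5&1,2,3,4,5\\ \hline
&X_1=D_4&1,1,2,4,4,6&1,2,3,4,6\\
\mathrm{II}&X_2=A_3\times A_3&2,2,3,3,4,4&1,2,3,4\\
&X_3=A_3\times G_2&1,2,2,3,4,6&1,2,3,4,6
\end{array}
\]
The degrees are listed in \cite[\S3.7]{Hu90}. The last column is immediate for the dihedral factors. For the other factors, a cycle of length $l$ in a signed permutation contributes $z^l\mp1$ to the characteristic polynomial. The factor $z^4+1$ does not occur in $D_4$, where the number of sign changes is even.

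\begin{lemm}\label{dep}
Triples I and II are dependent.
\end{lemm}

\begin{proof}
The degrees add up to $19$ in each row of Triple I and to $18$ in each row of Triple II. Write $[d]=1-z^d$. Multiplying the identity $(1+z^a)[b]+(1+z^b)[a]=2[a+b]$ by $[a][b]$ gives
\[
[2a][b]^2+[a]^2[2b]=2[a][b][a+b].
\]
For $(a,b)=(2,3)$, division by $[2]^4[3]^2[4][5][6]$ yields
\[
\frac1{[2]^4[5][6]}+\frac1{[2]^2[3]^2[4][5]}=\frac2{[2]^3[3][4][6]}.
\]
For $(a,b)=(1,3)$, division by $[1]^2[2]^2[3]^2[4]^2[6]$ yields
\[
\frac1{[1]^2[2][4]^2[6]}+\frac1{[2]^2[3]^2[4]^2}=\frac2{[1][2]^2[3][4][6]}.\qedhere
\]
\end{proof}

\subsection{Types}
For an orthogonal map $w$, put $Q_w=2-w-w^{-1}$. This is a symmetric operator which commutes with $w$ and satisfies $\langle Q_wx,x\rangle=|x-wx|^2$. An eigenvalue $e^{i\theta}$ of $w$ corresponds to the eigenvalue $2-2\cos\theta$ of $Q_w$. Eigenvalues of orders $6$, $4$ and $3$ thus correspond to $1$, $2$ and $3$, and $e^{2\pi i/5}$ corresponds to
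\[
\kappa=\frac{5-\sqrt5}{2}\in(1,2).
\]

\begin{defi}
Let $\Sigma(X)$ be the set of all eigenvalues of the operators $Q_w$ with $w\in X$. Let $\Sigma^\circ(X)$ consist of those which, for some $w\in X$, have an eigenvector lying on no mirror of $X$. For $W=Y_1\times Y_2\times Y_3\subset\Or(6)^3$, the sets of \textbf{types} and \textbf{interior types} are
\[
T(W)=\prod_{i=1}^3\Sigma(Y_i),\qquad T^\circ(W)=\prod_{i=1}^3\Sigma^\circ(Y_i).
\]
\end{defi}

All orders in the table are at most $6$. Hence no element of $W_\pm$ has an eigenvalue $e^{i\theta}$ with $0<\theta<\pi/3$, and every nonzero entry of a type is at least $1$.

\begin{lemm}\label{chiral}\mbox{}
\begin{enumerate}
\item For Triple I, the vector $c^*=(1,2,\kappa)$ belongs to $T(W_+)$, and none of its cyclic permutations belongs to $T(W_-)$.
\item For Triple II, the vector $c^*=(1,2,3)$ belongs to $T^\circ(W_+)$, and none of its cyclic permutations belongs to $T^\circ(W_-)$.
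\end{enumerate}
\end{lemm}

\begin{proof}
(1) The table shows that $c^*\in T(W_+)$. Recall that $T(W_-)=\Sigma(X_1)\times\Sigma(X_3)\times\Sigma(X_2)$. The vectors $(1,2,\kappa)$, $(2,\kappa,1)$ and $(\kappa,1,2)$ are excluded because $\kappa\notin\Sigma(X_2)$, $2\notin\Sigma(X_1)$ and $1\notin\Sigma(X_3)$, respectively.

(2) For the element $w(a,b,c,d)=(b,c,-a,-d)$ of $D_4$, the vector $(1,3,2,0)$ is an eigenvector of $Q_w$ with eigenvalue $1$. Its coordinates have distinct absolute values, so it lies on no mirror. Realize $A_3$ as the symmetric group acting on vectors in $\R^4$ with coordinate sum zero. The vector $(1,2,-1,-2)$ has eigenvalue $2$ for the cycle $(1234)$, and $(1,2,-3,0)$ has eigenvalue $3$ for the cycle $(123)$. Both have distinct coordinates. Finally, $Q_w=3$ for the rotation by $2\pi/3$ in $G_2$. It follows that $c^*\in T^\circ(W_+)$.

A vector on no mirror of $A_3\times G_2$ has nonzero components for both factors. Hence $\Sigma^\circ(X_3)\subset\Sigma(A_3)\cap\Sigma(G_2)$, which contains neither $1$ nor $2$. This excludes $(1,2,3)$ and $(3,1,2)$. The vector $(2,3,1)$ is excluded because $1\notin\Sigma(X_2)$.
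\end{proof}

\section{Short periodic orbits}\label{short}

\subsection{Orbits in a nearly round oval}
The ovals we use are close to the ball only in the $C^1$ sense, so the next proposition makes no assumption on the size of the curvature. The constant $1.03$ is chosen because
\begin{equation}\label{numbers}
1.03<4\sin\frac{\pi}{12}=\sqrt6-\sqrt2<\frac\pi3.
\end{equation}

\begin{prop}\label{onebounce}
Let $W\subset\Or(n)$ be a finite group, no element of which has an eigenvalue $e^{i\theta}$ with $0<\theta<\pi/3$. There exists an $\eps_0\in(0,0.01]$ with the following property. Let $K$ be a $W$-invariant oval such that
\begin{equation}\label{round}
|\nu(x)-x|\le\eps_0\qquad\text{for all }x\in\partial K.
\end{equation}
If an orbit $\gamma$ in $K$ satisfies \eqref{tw} with $w\in W$ and $0<L\le1.03$, then it is polygonal and has exactly one vertex in the time interval $[0,L)$.
\end{prop}

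\begin{proof}
Suppose first that $|\nu(x)-x|\le\eps<1$ on $\partial K$ and that $\gamma$ satisfies \eqref{tw}. In the sense of distributions,
\[
\gamma''=-\nu(\gamma)\,\mu,
\]
where $\mu$ is a nonnegative $L$-periodic measure carried by the times at which $\gamma\in\partial K$. It is a sum of point masses if $\gamma$ is polygonal, and the normal curvature times $dt$ if $\gamma$ is a geodesic. Therefore
\[
\langle\gamma,\gamma'\rangle'=1-\langle\gamma,\nu\rangle\mu,\qquad(\gamma\wedge\gamma')'=-(\gamma\wedge\nu)\mu.
\]
On $\partial K$ we have $\langle x,\nu\rangle\ge1-\eps$ and $|x\wedge\nu|\le\eps$. Since $\langle\gamma,\gamma'\rangle$ is $L$-periodic, the first identity gives $\mu([0,L))\le L/(1-\eps)$. By the second, the total variation of $\gamma\wedge\gamma'$ over a period is at most $\eps L/(1-\eps)$.

Now assume that there are counterexamples $(K_j,\gamma_j,L_j,w_j)$ with $\eps_j\to0$. A polygonal orbit has at least one vertex per period, so each $\gamma_j$ is either a geodesic or has at least two. This persists when $(L_j,w_j)$ is replaced by $(kL_j,w_j^k)$, so we may assume that $L_j\ge1/2$. Passing to a subsequence, we may also assume that $w_j=w$, that $L_j\to L\in[1/2,1.03]$, and that $\gamma_j\to\gamma$ locally uniformly. By the estimate above, we can arrange that $\gamma_j\wedge\gamma_j'$ converges to a constant bivector $J$, uniformly on bounded intervals. Since $\gamma_j'\to\gamma'$ weakly, we have almost everywhere
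\[
|\gamma|\le1,\qquad|\gamma'|\le1,\qquad\gamma\wedge\gamma'=J,\qquad\gamma(t+L)=w\gamma(t).
\]
Set $p=|J|\le1$. If $p>0$, then $\gamma$ lies in the plane of $J$ and turns about the origin with angular speed $p/|\gamma|^2$. Moreover $w$ fixes $J$, so it acts on this plane as the rotation through the angle $\theta>0$ which $\gamma$ sweeps out in time $L$. Our hypothesis on $W$ then forces
\begin{equation}\label{angle}
\theta\ge\pi/3.
\end{equation}

If $p=1$, then $|\gamma|=1$ and $\theta=L$, which contradicts \eqref{numbers} and \eqref{angle}.

Suppose that $p<1$. At times in a bounded interval at which $\gamma_j\in\partial K_j$, either one-sided velocity satisfies
\[
\langle\gamma_j,\gamma_j'\rangle^2=|\gamma_j|^2-|\gamma_j\wedge\gamma_j'|^2=1-p^2+o(1).
\]
Along a geodesic of $\partial K_j$ we would have $|\langle\gamma_j,\gamma_j'\rangle|\le\eps_j$, so $\gamma_j$ is polygonal for large $j$. Along each chord, $\langle\gamma_j,\gamma_j'\rangle$ increases at unit rate from a value at most $\eps_j$ to a value at least $-\eps_j$. The lengths of the chords therefore tend to $2\sqrt{1-p^2}>0$. Hence the number $q\ge2$ of chords per period is eventually constant, and $L=2q\sqrt{1-p^2}$. In particular $p>0$, and $\gamma$ is a polygonal path inscribed in a unit circle, with sides of length $L/q$. Since $\arcsin(a)/a$ is increasing on $(0,1]$, we obtain from \eqref{numbers} that
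\[
\theta=2q\arcsin\frac L{2q}\le4\arcsin\frac L4<\frac\pi3.
\]
This again contradicts \eqref{angle}.
\end{proof}

\subsection{Equations for the lengths}
Let $\Phi$ be a smooth function on a neighborhood of $[0,4]^3$ with positive partial derivatives $\partial_i\Phi$, and suppose that
\begin{equation}\label{body}
K=\big\{x\in\R^n:\ |x|<2,\ \ \Phi(|x_1|^2,|x_2|^2,|x_3|^2)+|y|^2<1\big\}
\end{equation}
is an oval satisfying \eqref{round}. For a nonzero vector $c\in[0,\infty)^3$, consider the system
\begin{equation}\label{system}
\begin{cases}
\Phi(u)=1,\\
\tau\,\partial_i\Phi(u)=c_i&\text{if }c_i>0,\\
u_i=0&\text{if }c_i=0.
\end{cases}
\end{equation}
By a \textbf{solution} we mean a pair $(u,\tau)$ satisfying \eqref{system} with $\tau>0$, $u\in[0,\infty)^3$ and $u_1+u_2+u_3<4$.

\begin{prop}\label{lengths}
Let $W$ be $W_+$ or $W_-$ for Triple I or II, and let $\Omega$ be the $W$-sector of \eqref{body}.
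\begin{enumerate}
\item If $L\in\lsp(\Omega)$ and $L\le1.03$, then $L^2=c\cdot u$ for some nonzero $c\in T(W)$ and some solution $(u,\tau)$ of \eqref{system}. Moreover, $L\ge0.99$. If $L\in\lsp^\circ(\Omega)$, we can take $c\in T^\circ(W)$.
\item If $c\in T(W)$ and $(u,\tau)$ is a solution with all $u_i>0$, then $\sqrt{c\cdot u}\in\lsp(\Omega)$. If $c\in T^\circ(W)$, then $\sqrt{c\cdot u}\in\lsp^\circ(\Omega)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $W=Y_1\times Y_2\times Y_3$. Let $x\in\partial K$ and $w=(w_1,w_2,w_3)\in W$. The path with vertices $w^kx$, $k\in\Z$, has sides of equal length. It is therefore a billiard orbit if and only if
\[
(x-w^{-1}x)-(wx-x)=Q_wx
\]
is a positive multiple of $\nu(x)$. With $u_i=|x_i|^2$, this means that for some $\tau>0$,
\begin{equation}\label{crit}
y=0,\qquad Q_{w_i}x_i=\tau\,\partial_i\Phi(u)\,x_i\quad(i=1,2,3).
\end{equation}

(1) By Lemma \ref{twisted} and Proposition \ref{onebounce}, an orbit of period $L$ comes from such a path $\gamma$, with $L=|x-wx|$. Put $c_i=\tau\partial_i\Phi(u)$ if $x_i\ne0$, and $c_i=0$ otherwise. Then $c\in T(W)$, the pair $(u,\tau)$ is a solution, and
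\[
L^2=\langle Q_wx,x\rangle=c\cdot u\ge|x|^2\ge0.99^2.
\]
If the orbit is interior, some point of $\gamma$ lies on no mirror of $W$. Its $i$-th component lies on no mirror of $Y_i$, and in particular is nonzero. This component is a linear combination of the vectors $w_i^kx_i$, so it is an eigenvector of $Q_{w_i}$ with eigenvalue $c_i$. Hence $c\in T^\circ(W)$.

(2) All $c_i$ are positive. Choose $w_i\in Y_i$ and $x_i$ with $Q_{w_i}x_i=c_ix_i$ and $|x_i|^2=u_i$. Then $x=(x_1,x_2,x_3,0)$ lies on $\partial K$ and satisfies \eqref{crit}, which gives an orbit of period $\sqrt{c\cdot u}$. If $c\in T^\circ(W)$, we can choose $x$ on no mirror. No vertex $w^kx$ then lies on a mirror, so each chord meets each mirror at most once and the folded orbit is interior.
\end{proof}

\section{Deforming the oval}\label{deform}

Fix Triple I or II, and let $c^*$ be the vector from Lemma \ref{chiral}. In both cases $c_1^*=1$, while $c^*_2$ and $c^*_3$ are distinct numbers in $(1,3]$. Fix an $\eps_0$ for which Proposition \ref{onebounce} holds for both $W_+$ and $W_-$.

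\subsection{The initial oval}
For the ball, all $\partial_i\Phi$ are equal, so \eqref{system} has no solution with $c=c^*$. We therefore increase the curvature near the subspaces $x_i=0$. For small $\delta>0$, set
\[
g(v)=v+6\delta\sqrt{\delta^2+v},\qquad\Phi_0(u)=g(u_1)+g(u_2)+g(u_3).
\]
The function $g$ is analytic for $v>-\delta^2$ and has $g''<0$. Its derivative
\[
g'(v)=1+\frac{3\delta}{\sqrt{\delta^2+v}}
\]
is a decreasing bijection from $[0,\infty)$ onto $(1,4]$. The defining function in \eqref{body} becomes
\[
F_0(x)=|x|^2+6\delta\sum_{i=1}^3\sqrt{\delta^2+|x_i|^2}.
\]
Each square root is convex in $x$, so the Hessian of $F_0$ is positive definite. As $\delta\to0$, we have $F_0\to|x|^2$ in $C^1$ on $\{|x|\le2\}$. For small $\delta$, the set \eqref{body} with $\Phi=\Phi_0$ is therefore an oval which satisfies \eqref{round} with strict inequality.

\begin{lemm}\label{base}
For $\Phi=\Phi_0$ and any nonzero $c\in[0,\infty)^3$, the system \eqref{system} has at most one solution, which we denote by $(u(c),\tau(c))$. For $c=c^*$ and small $\delta$, a solution exists, the coordinates of $u(c^*)$ are positive and distinct, and $c^*\cdot u(c^*)=1+O(\delta)$.
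\end{lemm}

\begin{proof}
If $c_i>0$, the equation $g'(u_i)=c_i/\tau$ makes $u_i$ a strictly increasing function of $\tau$. Hence $\Phi_0(u)$ is strictly increasing in $\tau$, which proves uniqueness.

For existence, let $u_1\in[1/4,1]$ and put $\tau=1/g'(u_1)=1+O(\delta)$. For $i=2,3$ and small $\delta$, the number $c_i^*/\tau$ lies in a fixed compact subinterval of $(1,4)$. Thus $g'(u_i)=c_i^*/\tau$ has a solution with $0<u_i=O(\delta^2)$, which depends continuously on $u_1$. Then $\Phi_0(u)=u_1+O(\delta)$ is less than $1$ at $u_1=1/4$, and it is at least $g(1)>1$ at $u_1=1$. It therefore equals $1$ at some $u_1=1+O(\delta)$. The $u_i$ are distinct because the $c_i^*$ are.
\end{proof}

We now fix $\delta$ so small that all of the above holds and
\[
L_0:=\sqrt{c^*\cdot u(c^*)}<1.02.
\]

\subsection{First variation of the lengths}
Let $P$ be a real polynomial on $\R^3$ which is invariant under cyclic permutations. Put $\Phi_s=\Phi_0+sP$, and let $K_s$ be the corresponding set \eqref{body}. For small $|s|$, the partial derivatives of $\Phi_s$ are positive on $[0,4]^3$, and the defining function of $K_s$ has positive definite Hessian on $\{|x|\le2\}$. Hence $K_s$ is an oval with real analytic boundary which satisfies \eqref{round}. It has the symmetries required in Proposition \ref{iso}.

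\begin{lemm}\label{variation}
Fix a nonzero $c\in[0,\infty)^3$, and consider \eqref{system} with $\Phi=\Phi_s$ for small $|s|$. If there is no solution for $s=0$, then there is none for small $|s|$. Otherwise, there is a smooth curve $u(c,s)\in\R^3$ with $u(c,0)=u(c)$ such that every solution has $u=u(c,s)$, and
\begin{equation}\label{first}
c\cdot u(c,s)=c\cdot u(c)-\tau(c)P(u(c))\,s+O(s^2).
\end{equation}
If all coordinates of $u(c)$ are positive, then a solution with $u=u(c,s)$ exists.
\end{lemm}

\begin{proof}
As $s\to0$, solutions $(u,\tau)$ remain bounded, with $\tau$ bounded away from zero. Any limit point is a solution for $s=0$, since $\Phi_0(u)=1$ implies $u_1+u_2+u_3<1$. This proves the first claim, and shows in the remaining case that all solutions are close to $(u(c),\tau(c))$.

Let $I=\{i:c_i>0\}$, and regard \eqref{system} as a system for $(u_i)_{i\in I}$ and $\tau$. A vector $(\dot u,\dot\tau)$ in the kernel of its linearization at $s=0$ satisfies
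\[
\tau g''(u_i)\dot u_i+g'(u_i)\dot\tau=0\quad(i\in I),\qquad\sum_{i\in I}g'(u_i)\dot u_i=0.
\]
Hence $\dot\tau\sum_{i\in I}g'(u_i)^2/g''(u_i)=0$. Every term of this sum is negative, so $\dot\tau=0$ and $\dot u=0$. The implicit function theorem now gives a locally unique smooth curve satisfying \eqref{system}. It consists of solutions as long as its coordinates are nonnegative. Finally, differentiating $\Phi_s(u(c,s))=1$ at $s=0$ gives
\[
\sum_{i\in I}g'(u_i(c))\,\partial_su_i(c,0)=-P(u(c)),
\]
and multiplying by $\tau(c)$ yields \eqref{first}.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorems \ref{main} and \ref{interior}}
For Theorem \ref{main}, we use Triple I and write $T_\pm=T(W_\pm)\setminus\{0\}$ and $\Lambda=\lsp$. For Theorem \ref{interior}, we use Triple II and write $T_\pm=T^\circ(W_\pm)\setminus\{0\}$ and $\Lambda=\lsp^\circ$.

Put $c^+=c^*$ and $c^-=(c_1^*,c_3^*,c_2^*)$. Exchanging the last two coordinates interchanges $T_+$ and $T_-$, and takes the cyclic permutations of $c^+$ to those of $c^-$. Lemma \ref{chiral} therefore gives
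\begin{equation}\label{key}
c^\pm\in T_\pm,\qquad\text{and no cyclic permutation of $c^\pm$ lies in $T_\mp$.}
\end{equation}
Since $\Phi_0$ is symmetric, $u(c^-)$ is obtained from $u(c^+)$ by the same exchange, and $\tau(c^-)=\tau(c^+)=:\tau_0$. Let $O_\pm$ be the set of cyclic permutations of $u(c^\pm)$. The sets $O_+$ and $O_-$ are disjoint, because the coordinates of $u(c^+)$ are distinct.

Let $U$ be the finite set of all cyclic permutations of the points $u(c)$, for those $c\in T_+\cup T_-$ for which $u(c)$ exists. By interpolation, followed by averaging over cyclic permutations, there is a cyclically invariant polynomial $P$ such that
\[
P=1\text{ on }O_+,\qquad P=-1\text{ on }O_-,\qquad P=0\text{ on }U\setminus(O_+\cup O_-).
\]
For small $s>0$, let $\Omega_\pm$ be the $W_\pm$-sector of $K_s$. By Proposition \ref{iso} and Lemma \ref{dep}, these domains have the same Dirichlet spectrum and the same Neumann spectrum. Define $L_\pm>0$ by
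\[
L_\pm^2=c^\pm\cdot u(c^\pm,s)=L_0^2\mp\tau_0s+O(s^2).
\]
Then $L_\pm<1.02$, and $L_\pm\in\Lambda(\Omega_\pm)$ by Lemma \ref{variation} and Proposition \ref{lengths}(2).

By Proposition \ref{lengths}(1) and Lemma \ref{variation}, the square of every element of $\Lambda(\Omega_-)\cap(0,1.03]$ is one of the finitely many numbers $c\cdot u(c,s)$ with $c\in T_-$. To prove that $L_+\notin\overline{\Lambda(\Omega_-)}$, it suffices to show that each of them differs from $L_+^2$ for small $s>0$. This is clear if $c\cdot u(c)\ne L_0^2$.

Suppose then that $c\cdot u(c)=L_0^2$. We claim that $u(c)\notin O_+$. Otherwise $u(c)=\sigma u(c^+)$ for a cyclic permutation $\sigma$. All coordinates of $u(c)$ are then positive, so all $c_i$ are positive, and \eqref{system} gives
\[
c=\tau(c)\nabla\Phi_0(u(c))=\frac{\tau(c)}{\tau_0}\,\sigma c^+.
\]
Taking the scalar product with $u(c)$ shows that $\tau(c)=\tau_0$. Thus $c=\sigma c^+$, contrary to \eqref{key}. This proves the claim.

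It follows that $P(u(c))\le0$, and \eqref{first} gives
\[
c\cdot u(c,s)-L_+^2\ge\tau_0s+O(s^2)>0
\]
for small $s>0$. Hence $L_+\notin\overline{\Lambda(\Omega_-)}$.

In the same way, if $c\in T_+$ and $c\cdot u(c)=L_0^2$, then $u(c)\notin O_-$. So $P(u(c))\ge0$ and $L_-^2-c\cdot u(c,s)\ge\tau_0s+O(s^2)>0$. Hence $L_-\notin\overline{\Lambda(\Omega_+)}$, which completes the proof of both theorems.\qed

\subsection{Proof of Corollary \ref{many}}
Take $2r$ of the pairs $\Omega_\pm^j$ just constructed, in dimensions which add up to $n$. We use Theorem \ref{main} for $j\le r$ and Theorem \ref{interior} for $j>r$. Let $L_+^j<1.02$ be the distinguished length of $\Omega_+^j$. By Proposition \ref{lengths}(1) and Lemma \ref{variation}, the sets
\[
S_j=\big(\lsp(\Omega_+^j)\cup\lsp(\Omega_-^j)\big)\cap(0,1.03]
\]
are finite subsets of $[0.99,1.03]$. Choose $\rho_j\in[1,1.005]$ so that the sets $\rho_jS_j$ are pairwise disjoint. For $e\in\{+,-\}^r$, put
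\[
\Omega_e=\prod_{j=1}^r\big(\rho_j\Omega^j_{e_j}\times\rho_{j+r}\Omega^{j+r}_{e_j}\big).
\]
These domains are convex. By separation of variables, they are isospectral for both boundary conditions.

In a product, the components of a billiard orbit move independently at constant speeds, possibly zero. The square of the length of a periodic orbit is the sum of the squares of the lengths of its components. Since $0.99\sqrt2>1.03$, an orbit of length at most $1.03$ moves in only one factor. It is interior exactly when that component is interior and the others rest at interior points. As $\rho_jL_+^j<1.03$, we conclude that for $j\le r$,
\[
\rho_jL^j_+\in\lsp(\Omega_e)\iff e_j=+\iff\rho_{j+r}L^{j+r}_+\in\lsp^\circ(\Omega_e).
\]
Each of $\lsp(\Omega_e)$ and $\lsp^\circ(\Omega_e)$ therefore determines $e$.\qed

\end{document}
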